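\documentclass[12pt]{amsart}

\usepackage{amsfonts, amssymb, amsthm, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\vep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ord}{\operatorname{ord}}

\title[Perturbations without hyperinvariant subspaces]
{Hypercyclic compact perturbations of unitary operators without
hyperinvariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
By a theorem of V.I. Macaev, a non-scalar perturbation $U+K$ of a unitary or
self-adjoint operator has a nontrivial hyperinvariant subspace if the singular
values of $K$ satisfy $\sum s_n(K)/n<\infty$. We show that this fails for
general compact $K$ and that Macaev's condition is exact. If
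$\tau_n\downarrow0$ and $\sum\tau_n/n=\infty$, then every unitary operator
whose spectrum is an arc or the circle has a perturbation with
$s_n(K)\le\tau_n$ which is hypercyclic and has no nontrivial hyperinvariant
subspace. All nontrivial hyperinvariant subspaces can be removed in the same
way from a self-adjoint operator whose spectrum is an interval. For a diagonal
operator whose spectrum is a disk, $\sum\tau_n=\infty$ is enough.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a bounded operator on a separable infinite-dimensional complex
Hilbert space. It is {\it hypercyclic} if one of its orbits
$\{T^nf\}_{n\ge0}$ is dense; see \cite{BM} for the general theory. A closed
subspace is {\it hyperinvariant} for $T$ if it is invariant for the whole
commutant $\{T\}'$. Thus $T$ has no nontrivial hyperinvariant subspace exactly
when its commutant is {\it transitive}, that is, $\{T\}'f$ is dense for every
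$f\ne0$. A unitary operator has neither dense orbits nor, unless it is scalar,
a transitive commutant. We are interested in how large a perturbation must be
to change this.

For dense orbits very little is needed. S.~Shkarin \cite{shk} found a
hypercyclic rank two perturbation of a unitary operator, and S.~Grivaux
\cite{gr} lowered the rank to one. A.~Baranov and A.~Lishanskii \cite{BL}, and
then A.~Baranov, V.~Kapustin and A.~Lishanskii \cite{BKL}, obtained such
examples from functional models; in \cite{BKL} the spectrum is any perfect
Carleson set. All these operators have complete systems of eigenvectors. Some
spectral structure has to survive, because of the following classical result.
Here $s_1(K)\ge s_2(K)\ge\dots$ are the singular values of $K$.

\begin{theorem}[V.I. Macaev, \cite{mac, LM}]
\label{macaev}
Let $A$ be a bounded self-adjoint operator and let $K$ be a compact operator
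with $\sum_n s_n(K)/n<\infty$. If the spectrum of $A+K$ has more than one
point, then $A+K$ has a nontrivial hyperinvariant subspace.
\end{theorem}

The subspaces in this theorem are spectral subspaces; see also
\cite[Chapter 6]{RR}. If the spectrum is a point and $A+K$ is not scalar, the
same conclusion holds by V.I.~Lomonosov's theorem \cite{lom1}. What happens for
an arbitrary compact $K$ is an old problem, both for invariant and for
hyperinvariant subspaces (see the introduction of \cite{GG} for its history).
Lomonosov \cite{lom2} and A.~Simoni\v{c} \cite{sim} showed that there is always
a nontrivial real-linear invariant subspace.

There is a parallel line of work on normal operators, prompted by C.~Pearcy's
question about rank one perturbations of a diagonal operator whose eigenvalues
are dense in the disk. Hyperinvariant subspaces were found for large classes of
finite rank and trace class perturbations of diagonal operators in
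\cite{FJKP, FX, GG, GG2}. Recently K.~Guo, C.~Jiang, P.~Wang and Z.~Zhu
\cite{GJWZ} obtained invariant subspaces for trace class perturbations of
subnormal operators. On the negative side, a nonzero quasinilpotent operator
with a transitive commutant was constructed in 2026 \cite{OAI}, and a Hilbert
space operator without nontrivial invariant subspaces was given by Claude
(Anthropic); see the account in \cite{conv}. A quasinilpotent operator cannot be
a compact perturbation of a unitary one, and it is a compact perturbation of a
normal one only if it is compact.

In this paper we solve the hyperinvariant subspace problem for compact
perturbations of unitary and of self-adjoint operators. The answer is negative,
and counterexamples appear as soon as the series in Theorem \ref{macaev} is
allowed to diverge (see Theorems \ref{unit} and \ref{self} below). The
unperturbed operator can be prescribed, and in the unitary case the perturbed
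one is hypercyclic, although it has no eigenvectors. For Pearcy's diagonal
operator, counterexamples appear immediately beyond the trace class (Theorem
\ref{norm}). The corresponding problems for invariant subspaces are not solved
here; see Subsection \ref{link}.

The construction is elementary and does not use the counterexamples just
mentioned. From C.J.~Read's work \cite{read} we borrow the general plan of
treating the head of a vector by compactness and its tail by a uniform bound,
and the idea of dividing by a polynomial with a large coefficient of low order.
\bigskip

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Singular values and nilpotent matrices}

We write $\D$ for the open unit disk and $\T$ for its boundary. By a
{\it gauge} we mean a nonincreasing sequence $\tau=(\tau_n)_{n\ge1}$ of positive
numbers tending to zero. We write
$$
K\prec\tau \qquad\text{if}\qquad s_n(K)\le\tau_n\quad\text{for all } n\ge1.
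$$
Our main results are the following three theorems.

\begin{theorem}
\label{unit}
Let $U$ be a unitary operator whose spectrum is a nondegenerate arc or $\T$,
and let $\tau$ be a gauge. The following are equivalent\textup:
\smallskip

{\rm (i)} $\sum_n\tau_n/n=\infty$\textup;
\smallskip

{\rm (ii)} there is $K\prec\tau$ such that $U+K$ has no nontrivial
hyperinvariant subspace\textup;
\smallskip

{\rm (iii)} there is $K\prec\tau$ such that $U+K$ is hypercyclic and has no
nontrivial hyperinvariant subspace.
\end{theorem}

\begin{theorem}
\label{self}
Let $A$ be a bounded self-adjoint operator whose spectrum is a nondegenerate
interval, and let $\tau$ be a gauge. There is $K\prec\tau$ such that $A+K$ has
no nontrivial hyperinvariant subspace if and only if $\sum_n\tau_n/n=\infty$.
\end{theorem}

\begin{theorem}
\label{norm}
Let $N$ be a diagonal normal operator with $\sigma(N)=\overline{\D}$, and let
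$\tau$ be a gauge with $\sum_n\tau_n=\infty$. Then there is $K\prec\tau$ such
that $N+K$ has no nontrivial hyperinvariant subspace.
\end{theorem}

In each case the norm of $K$ can be made arbitrarily small. In Theorem
\ref{norm} the choice $\tau_n=1/n$ gives a perturbation which belongs to every
Schatten class $S_p$ with $p>1$.

We treat two situations at once:
\smallskip

(S) $\Sigma=[-1,1]$, and a gauge is {\it admissible} if $\sum\tau_n/n=\infty$;
\smallskip

(N) $\Sigma=\overline{\D}$, and a gauge is {\it admissible} if
$\sum\tau_n=\infty$.
\medskip

\subsection{Operations with gauges.}
If $\tau$ is admissible, then so are $(c\tau_{Ln})_n$ and $(\min(c,\tau_n))_n$
for any $c>0$ and any positive integer $L$. In particular, the gauges
$$
\tau^{(k)}_n=2^{-k}\tau_{2^kn},\qquad k\ge1,
$$
are admissible. Note also that $K\prec\tau$ whenever $K$ has rank at most $r$
and $\|K\|\le\tau_r$.

\begin{lemma}
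\label{sum}
If $K_k\prec\tau^{(k)}$ for all $k\ge1$, then $\sum_kK_k\prec\tau$.
\end{lemma}

\begin{proof}
The series converges in norm. Fix $n$ and put $n_k=\lceil n/2^k\rceil$. The
operator $K_k$ is within $\tau^{(k)}_{n_k}\le2^{-k}\tau_n$ of an operator of
rank at most $n_k-1<n/2^k$. So the sum is within $\tau_n$ of an operator of
rank less than $n$.
\end{proof}

The next lemma is a form of the Weyl--von Neumann--Kuroda theorem \cite{kur}.
We repeat the usual argument, since we need a bound for each singular value.

\begin{lemma}
\label{wvn}
Let $\tau$ be admissible and let $A_1,A_2$ be normal operators with spectrum
$\Sigma$. Assume that $A_1$ is diagonal and, in case {\rm (N)}, that $A_2$ is
diagonal too. Then $VA_1V^*-A_2\prec\tau$ for some unitary $V$.
\end{lemma}

\begin{proof}
Suppose first that both operators are diagonal. Their eigenvalue sequences are
dense in the perfect set $\Sigma$. Taking alternately the first unused term of
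each sequence, we can match the two sequences so that the terms of the $n$th
pair differ by at most $\tau_n$. This gives $V$.

By Lemma \ref{sum}, it remains to show in case (S) that, for any admissible
$\tau$, there is a diagonal self-adjoint $A_3$ with $\|A_3\|\le1$ and
$A_2-A_3\prec\tau$. Indeed, then $\sigma(A_3)=[-1,1]$, since the essential
spectrum is preserved.

Let $A$ be a self-adjoint contraction with spectral measure $E$, and let $h$ be
a vector. Split $[-1,1]$ into $k$ equal intervals $I_j$ and let $P$ be the
projection onto the span of the vectors $E(I_j)h$. Then $Ph=h$ and
$\|(I-P)AP\|\le1/k$. Hence $A$ differs from the self-adjoint contraction
$PAP+(I-P)A(I-P)$ by an operator of rank at most $2k$ and norm at most $1/k$.
For an admissible gauge $\tau'$ the sequence $k\tau'_{2k}$ is unbounded, so this
difference is $\prec\tau'$ for a suitable $k$. Start with $A=A_2$ and repeat the
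procedure on the range of $I-P$. At the $i$th step use $\tau'=\tau^{(i)}$ and
the projection of the $i$th vector of a fixed dense sequence. In the limit we
get an orthogonal sum $A_3$ of finite self-adjoint matrices, and Lemma
\ref{sum} applies.
\end{proof}

\subsection{Construction of the matrices $D$.}
We need nilpotent matrices which are close to normal ones and have $1$ as an
approximate eigenvalue. This is the place where the two divergence conditions
are essential. In case (S) we discretize the classical Volterra operators which
show that triangular truncation is unbounded beyond Macaev's ideal
\cite[Chapter III]{GK}. For approximation in the operator norm see \cite{her}.

Coordinates in $\C^m$ are numbered from $0$ to $m-1$. By $J$ we denote the
nilpotent Jordan block, $Je_j=e_{j+1}$, $Je_{m-1}=0$.

\begin{lemma}
\label{matr}
Let $\tau$ be admissible and $\vep>0$. There exist $m>\vep^{-2}$, a strictly
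lower triangular $m\times m$ matrix $D$ and a normal matrix $D_0$, self-adjoint
in case {\rm (S)}, such that
$$
\|D_0\|\le13,\qquad D-D_0\prec\tau,\qquad \|Dv-v\|<\vep,
$$
where $v=m^{-1/2}(1,\dots,1)$.
\end{lemma}

\begin{proof}
{\it Case} (S). Take a large $L$ and put $b_n=\theta\tau_{2n}$ for $n\le L$,
$b_{L+1}=0$, where $\theta$ is determined by $\sum_{n\le L}b_n/n=2\pi$. As
$\theta\to0$ when $L\to\infty$, we may assume that $\theta\le1$ and $b_1<\vep$.
For $m>2L$ let
$$
h(t)=\sum_{n\le L}b_n\sin2\pi nt,\qquad
D_{jk}=\frac1m\,h\Big(\frac{j-k}m\Big)\quad(j>k),
$$
with $D_{jk}=0$ for $j\le k$, and let $D_0=(D+D^*)/2$. Since $h$ is odd,
$D-D^*$ is the circulant with entries $m^{-1}h((j-k)/m)$. Its nonzero
eigenvalues are $\pm ib_n/2$. Hence $D-D_0\prec\tau$.

We have $\int_0^th=1-\sum_{n\le L}\frac{b_n}{2\pi n}\cos2\pi nt$. Comparing
integrals with Riemann sums, we get
$$
\lim_{m\to\infty}\|Dv-v\|^2
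=\frac12\sum_{n\le L}\Big(\frac{b_n}{2\pi n}\Big)^2<\vep^2,
\qquad
\limsup_{m\to\infty}\|D\|\le\int_0^1|h|.
$$
The bound $|\sum_{k\le n}\sin2\pi kt|\le\min(n,1/\sin\pi t)$ shows that this sum
has $L^1(0,1)$ norm at most $1+\log n\le2\sum_{k\le n}1/k$. Summation by parts
now gives
$$
\int_0^1|h|\le2\sum_{n\le L}(b_n-b_{n+1})\sum_{k\le n}\frac1k=4\pi<13.
$$
So any sufficiently large $m$ will do.
\smallskip

{\it Case} (N). Choose $L$ and $\theta\le1/4$ so that the numbers
$c_n=\theta\tau_n$, $n\le L$, have sum $1$. For $0<a<1$ let
$p_a=\sqrt{1-a^2}\,(a^j)_{j\ge0}$. These unit vectors of $\ell^2$ tend weakly to
zero as $a\to1$. So we can choose $a_1,\dots,a_L$ for which the Gram matrix of
$p_{a_1},\dots,p_{a_L}$ has norm at most $2$. Put
$$
\phi(z)=\sum_{n\le L}c_n\frac{(1-a_n)z}{1-a_nz}=\sum_{l\ge1}d_lz^l,\qquad
D=\phi(J),\qquad D_0=\phi(C),
$$
where $C$ is the cyclic shift on $\C^m$. Since $d_l\ge0$ and $\sum d_l=1$, we
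have $\|D_0\|\le1$, and $\|Dv-v\|\to0$ as $m\to\infty$. Further,
$$
(D_0-D)_{jk}=\sum_{i\ge1}d_{j-k+im}
=\sum_{n\le L}\frac{c_n(1-a_n)}{1-a_n^m}\,a_n^{j}\,a_n^{m-1-k}.
$$
Thus $D_0-D=P\Delta Q^*$. Here the columns of $P$ are the truncated vectors
$p_{a_n}$, the matrix $Q$ is $P$ with its rows reversed, and $\Delta$ is
diagonal with entries $c_n(1+a_n)^{-1}(1-a_n^m)^{-1}$. For large $m$ these
entries are at most $2c_n$. As $\|P\|\,\|Q\|\le2$, we get
$s_n(D_0-D)\le4c_n\le\tau_n$ for $n\le L$, and the other singular values vanish.
\end{proof}

\subsection{Vector polynomials at close nodes.}
Let $X$ be a finite-dimensional normed space and let $\PP$ be the space of
$X$-valued polynomials of degree less than $q$, with any norm. By $\ord r$ we
denote the order of the zero of $r$ at the origin, with $\ord0=\infty$. For
$\delta\ge0$ put
$$
\pi_\delta(z)=\prod_{j=0}^{q-1}(z-j\delta).
$$

\begin{lemma}
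\label{poly}
Let $1\le m\le q$, let $\vep>0$, and let $\mathcal C\subset\PP\times\PP$ be a
compact set such that $\ord r<\min(m,\ord p)$ for all $(r,p)\in\mathcal C$. For
every sufficiently small $\delta>0$ there is $c>0$ such that each
$(r,p)\in\mathcal C$ has the following properties\textup:
\smallskip

{\rm (i)} $\|r(j\delta)\|\ge c$ for at least $q-m$ indices
$j\in\{0,\dots,q-1\}$\textup;
\smallskip

{\rm (ii)} there are $\tilde p\in\PP$ and operators $R_j$ on $X$ such that
$\|\tilde p-p\|<\vep$, $\|R_j\|<\vep$ and $\tilde p(j\delta)=R_jr(j\delta)$ for
$0\le j<q$.
\end{lemma}

\begin{proof}
(i) For small $\delta$ no $r$ occurring in $\mathcal C$ vanishes at $m$ of the
nodes $j\delta$. Otherwise, letting $\delta\to0$, we would find by compactness
a pair in $\mathcal C$ with $r$ divisible by $z^m$. For such a $\delta$ the
$m$th smallest of the numbers $\|r(j\delta)\|$ is a positive continuous
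function on $\mathcal C$, so it is bounded below.

(ii) Fix $(r_0,p_0)\in\mathcal C$ and a linear functional $\psi$ on $X$ which
does not vanish on the lowest nonzero coefficient of $r_0$. The operator
function $p_0(z)\psi(\cdot)/\psi(r_0(z))$ is analytic at the origin and vanishes
there. Its Taylor polynomial $\Phi$ of degree $q-1$ satisfies $\Phi(0)=0$ and
$\Phi r_0\equiv p_0$ modulo $z^q$. Given $(r,p)$, let $\tilde p$ be the
remainder of $\Phi r$ modulo $\pi_\delta$ and let $R_j=\Phi(j\delta)$. The
remainder depends continuously on $(r,\delta)$, and $\pi_0=z^q$. So (ii) holds
for all $(r,p)$ in a neighborhood of $(r_0,p_0)$ and all sufficiently small
$\delta$. Finitely many such neighborhoods cover $\mathcal C$.
\end{proof}
\bigskip

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Construction of a perturbation with a transitive commutant}

In this section we assemble the matrices of Lemma \ref{matr} into one operator.
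Theorems \ref{unit}--\ref{norm} will follow from the next statement.

\begin{theorem}
\label{new}
Let $\tau$ be admissible. There exist a diagonal normal operator $A$ with
$\sigma(A)=\Sigma$ and an operator $K\prec\tau$ such that $T=A+K$ has no
nontrivial hyperinvariant subspace. Moreover, $T\Gamma=\Gamma L$ for some bounded
self-adjoint operator $L$ and some compact, positive, injective operator
$\Gamma$.
\end{theorem}

The space will be the completion of an increasing union of finite-dimensional
spaces. A {\it stage} is a finite-dimensional space $X$ with three Hilbert norms
$\|\cdot\|$, $|\cdot|_a$, $|\cdot|_b$, together with an operator $S$ on $X$ which
is self-adjoint with respect to both $|\cdot|_a$ and $|\cdot|_b$ and satisfies
$$
0\in\sigma(S)\subset[0,1/14).
$$
The corresponding operator norms are denoted by the same symbols.

The first norm is that of the final space. The other two will control the
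elements of the commutant on the summands added later. In the following lemma,
the first half of (iv) sends a vector close to a prescribed target. The second
half takes one more summand of that vector into account while keeping the
controlling norms bounded.

\begin{lemma}
\label{step}
Let $(X,S)$ be a stage with $|\cdot|_a\le\|\cdot\|$. Let $\tau$ be admissible,
$w\in\Sigma$ and $\eta>0$. Then there is a stage $(\widetilde X,\widetilde S)$,
with norms $\|\cdot\|$, $|\cdot|_{\tilde a}$, $|\cdot|_{\tilde b}$, such that
$(\widetilde X,\|\cdot\|)$ is an orthogonal sum $X\oplus Y$ and the following
hold.
\smallskip

{\rm (i)} $\widetilde S=(S\oplus B)+K$, where $B$ is normal,
$w\in\sigma(B)\subset\Sigma$ and $K\prec\tau$, all with respect to $\|\cdot\|$.
\smallskip

{\rm (ii)} For $x\in X$ and $y\in Y$,
$$
|x|_a^2\le|x+y|_{\tilde a}^2\le|x|_a^2+\eta^2\|x+y\|^2.
$$

{\rm (iii)} Each $F\in\{S\}'$ has an extension
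$\widetilde F=F\oplus F_Y\in\{\widetilde S\}'$ with
$$
\|F_Y\|\le\max(|F|_a,|F|_b),\qquad
|\widetilde F|_{\tilde a}=|F|_a,\qquad |\widetilde F|_{\tilde b}=|F|_b.
$$

{\rm (iv)} Let $x,f\in X$, $y\in Y$ and $u=x+y$. Assume that $\|u\|\le1$,
$\|f\|\le1$ and $|x|_a\ge\|y\|+\eta$. Then there is $G\in\{\widetilde S\}'$ with
$$
|G|_{\tilde b}\le1,\qquad Gu-f\in Y,\qquad
\|Gu-f\|\le\frac{2(\|y\|+\eta)}{|x|_a}.
$$
If, moreover, $f=Fx$ for some $F\in\{S\}'$ with $|F|_b\le1$, then $G$ can be
chosen so that also $|G|_{\tilde a}\le\max(|F|_a,1)$.
\end{lemma}

\begin{proof}
Let $\Lambda=\sigma(S)$ and $d=\dim X$, and let $E_\mu$, $\mu\in\Lambda$, be the
spectral projections of $S$. We shall choose the parameters in the order
$$
\vep,\quad (m,D,D_0),\quad M,\quad q,\quad \kappa,\quad \delta,\quad
\alpha,\quad\beta.
$$

{\it Step 1. The space.} Put
$\vep=\min\big(1/4,\ \eta/(3\sqrt d),\ \tau^{(2)}_d/\sqrt d\big)$.
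Apply Lemma \ref{matr} with this $\vep$ and the gauge
$\big(\min(1/4,\tau^{(1)}_{2d^2n}/2)\big)_n$ to get $m$, $D$, $D_0$ and $v$.
Then $\|D_0v-v\|\le1/2$, so $\|D_0\|\ge1/2$. Let $t_0$ be $w$ divided by an
eigenvalue of $D_0$ of maximal modulus. Thus $|t_0|\le2$ and
$w\in\sigma(t_0D_0)\subset\Sigma$. Put $t_\mu=0$ for $\mu\in\Lambda\setminus\{0\}$.

Choose $M>0$ and then an integer $q>2m$ so that, for all $x\in X$,
\begin{equation}
\label{Mq}
|x|_a\le\frac{\eta M}2\,|x|_b,\qquad
M\sqrt{\frac m{q-m}}\;|x|_b\le\eta\|x\|.
\end{equation}
We write $\C^q=\C^m\oplus\C^m\oplus\C^{q-2m}$ and regard $v$ as a vector of the
first summand. Let $Y=Y_*\oplus\bigoplus_{\mu\in\Lambda}Y_\mu$, where
\begin{align*}
Y_*&=\Big\{\gamma\in X^q:\ \sum_j\gamma_j=0\Big\}, &
\|\gamma\|^2&=\frac{M^2}q\sum_j|\gamma_j|_b^2,\\
Y_\mu&=X^q=X\otimes\C^q, & \|\xi\|^2&=\sum_j|\xi(j)|_a^2.
\end{align*}
Here and below $0\le j<q$. Vectors of $\widetilde X=X\oplus Y$ are written as
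$u=(x,\gamma,(\xi_\mu))$. By $\Pi_k$ we denote the projection of $X^q$ onto its
first $k$ coordinates.
\medskip

{\it Step 2. A second system of coordinates.} On $Y_\mu$ consider the operator
$$
Z_\mu=(S-\mu)\otimes(D\oplus0\oplus0)+t_\mu I\otimes(0\oplus D\oplus0)
+\kappa I\otimes J.
$$
It is a strictly lower triangular $q\times q$ matrix whose entries are
polynomials in $S$. For all small $\kappa>0$ the entries immediately below the
diagonal are invertible, and we consider only such $\kappa$. With $\PP$ as in
Lemma \ref{poly}, define $W_\mu:\PP\to Y_\mu$ by
$$
W_\mu\Big(\sum_iz^ih_i\Big)=\sum_iZ_\mu^i(h_i\otimes e_0).
$$
This is a lower triangular matrix with invertible diagonal entries, and all its
entries are polynomials in $S$. So $W_\mu$ is bijective, it commutes with the
coordinatewise action of $\{S\}'$, and
\begin{equation}
\label{ord}
\ord r\ge k\iff\Pi_kW_\mu r=0\qquad(1\le k\le q).
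\end{equation}
It carries multiplication by $z$ modulo $z^q$ to $Z_\mu$.

To $u=(x,\gamma,(\xi_\mu))$ we assign the new coordinates
$$
c_j=x+\gamma_j\in X,\qquad r_\mu=W_\mu^{-1}(\xi_\mu-x\otimes v)\in\PP.
$$
This is a linear bijection of $\widetilde X$ onto $X^q\oplus\PP^\Lambda$, with
inverse
\begin{equation}
\label{back}
x=\frac1q\sum_jc_j,\qquad\gamma_j=c_j-x,\qquad\xi_\mu=W_\mu r_\mu+x\otimes v.
\end{equation}

{\it Step 3. The operator.} For $\delta\ge0$ define $S_\delta$ on $\widetilde X$
by
$$
c_j\mapsto(S+j\delta)c_j,\qquad
r_\mu\mapsto(\mu+z)r_\mu\ \text{ modulo }\pi_\delta.
$$
It depends continuously on $\delta$. By \eqref{back}, $S_0$ acts in the original
coordinates by $x\mapsto Sx$, $\gamma_j\mapsto S\gamma_j$ and
$$
\xi_\mu\mapsto(\mu+Z_\mu)\xi_\mu+(S-\mu)x\otimes(v-Dv)-\kappa\,x\otimes Jv.
$$
Let $B$ act on $Y_*$ by $\gamma_j\mapsto S\gamma_j$ and on $Y_\mu$ as
$$
\mu+(S-\mu)\otimes(D_0\oplus0\oplus0)+t_\mu I\otimes(0\oplus D_0\oplus0).
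$$
Since $S$ is self-adjoint in both auxiliary norms, $B$ is normal, and it is
self-adjoint in case (S). As $0\in\Lambda\subset[0,1/14)$ and $\|D_0\|\le13$, we
have $w\in\sigma(B)\subset\Sigma$.

Write $S_\delta-(S\oplus B)=K_1+K_2+K_3$, as follows. The operator $K_1$ comes
from replacing $D$ by $D_0$ in the $Z_\mu$. Apart from a zero summand, it is an
orthogonal sum of at most $2d^2$ multiples of $D-D_0$ with coefficients of
modulus at most $2$. So $K_1\prec\tau^{(1)}$. The operator $K_2$ sends $u$ to
$((S-\mu)x\otimes(v-Dv))_\mu$. It has rank at most $d$ and norm at most
$\vep\sqrt d$, so $K_2\prec\tau^{(2)}$. Finally, $K_3$ is the sum of
$S_\delta-S_0$ and $\kappa$ times a fixed operator. We fix $\kappa$ so small
that $\|K_3\|\le\tau^{(3)}_{\dim\widetilde X}$ for all sufficiently small
$\delta$.

Let $\mathcal C$ be the set of pairs $(r,p)\in\PP\times\PP$ such that, for some
$\mu\in\Lambda$ and some $1\le k\le m$,
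$$
\|W_\mu r\|\le2,\qquad\|W_\mu p\|\le1,\qquad
\|\Pi_kW_\mu r\|\ge\vep,\qquad\Pi_kW_\mu p=0.
$$
This compact set does not depend on $\delta$, and by \eqref{ord} it satisfies
the hypothesis of Lemma \ref{poly}. We fix $\delta>0$ so small that the above
bound for $K_3$ holds, that $\max\Lambda+q\delta<1/14$, and that both conclusions
of Lemma \ref{poly} hold, the second one with
\begin{equation}
\label{tol}
\|W_\mu(\tilde p-p)\|\le\vep\ \ (\mu\in\Lambda),\qquad
|R_j|_a\le\tfrac12,\qquad|R_j|_b\le\tfrac12.
\end{equation}
Put $\widetilde S=S_\delta$. Assertion (i) follows from Lemma \ref{sum}.
\medskip

{\it Step 4. The auxiliary norms.} The vectors $c_j$ and $r_\mu(j\delta)$ are
independent coordinates on $\widetilde X$. The operator $\widetilde S$ acts on
$c_j$ as $S+j\delta$ and on $r_\mu(j\delta)$ as the real scalar $\mu+j\delta$.
For $\alpha,\beta>0$ put
\begin{align*}
|u|_{\tilde a}^2&=\frac1q\sum_j|c_j|_a^2
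+\alpha^2\sum_{\mu,j}|r_\mu(j\delta)|_a^2,\\
|u|_{\tilde b}^2&=\frac1q\sum_j|c_j|_b^2
+\beta^2\sum_{\mu,j}|r_\mu(j\delta)|_b^2.
\end{align*}
Then $(\widetilde X,\widetilde S)$ is a stage. We have
$q^{-1}\sum|c_j|_a^2=|x|_a^2+q^{-1}\sum|\gamma_j|_a^2$, and the last term is at
most $\eta^2\|\gamma\|^2/4$ by \eqref{Mq}. Hence (ii) holds once we fix a
sufficiently small $\alpha$.

Given $F\in\{S\}'$, let $\widetilde F$ act as $F$ on every $c_j$ and every
$r_\mu(j\delta)$. It commutes with $\widetilde S$, and
$|\widetilde F|_{\tilde a}=|F|_a$, $|\widetilde F|_{\tilde b}=|F|_b$. Since
$W_\mu$ commutes with $F$, formulas \eqref{back} show that $\widetilde F$ also
acts as $F$ on $x$, on every $\gamma_j$ and on every $\xi_\mu(j)$. This proves
(iii) for any value of $\beta$.
\medskip

{\it Step 5. Correction in the spaces $Y_\mu$.} Let
$u=x+y=(x,\gamma,(\xi_\mu))$ and $f$ be as in (iv). Note that $|x|_a\le1$ and
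$|f|_a\le1$. For each $\mu$ let $k_\mu$ be the least positive integer with
$$
|x|_a\sqrt{k_\mu/m}\ge\|\xi_\mu\|+\vep.
$$
We have $k_\mu\le m$, because $|x|_a\ge\|y\|+\eta$. The left-hand side equals
$\|\Pi_{k_\mu}(x\otimes v)\|$, whence $\|\Pi_{k_\mu}W_\mu r_\mu\|\ge\vep$. Define
$p_\mu\in\PP$ by
$$
W_\mu p_\mu=\Pi_{k_\mu}(f\otimes v)-f\otimes v.
$$
Then $(r_\mu,p_\mu)\in\mathcal C$. Take $\tilde p_\mu$ and operators $R_{\mu j}$
from Lemma \ref{poly}(ii). Let $R$ be the operator on $\widetilde X$ which acts
as zero on the coordinates $c_j$ and as $R_{\mu j}$ on the coordinate
$r_\mu(j\delta)$. It commutes with $\widetilde S$, which is scalar on each of the
latter coordinates. By \eqref{tol}, $|R|_{\tilde a}\le1/2$ and
$|R|_{\tilde b}\le1/2$.

We shall take $G=\Theta+R$, where $\Theta\in\{\widetilde S\}'$ has its range in
the subspace on which all $r_\mu$ vanish, and the coordinates $c_j'$ of
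$\Theta u$ satisfy
\begin{equation}
\label{goal}
\frac1q\sum_jc_j'=f,\qquad\big\|(c_j'-f)_j\big\|_{Y_*}\le\|y\|+\eta.
\end{equation}
Suppose this is done. By \eqref{back}, the $X$-component of $Gu$ is $f$, its
$Y_*$-component is $(c_j'-f)_j$, and its $Y_\mu$-component is
$$
\xi_\mu'=W_\mu\tilde p_\mu+f\otimes v
=\Pi_{k_\mu}(f\otimes v)+W_\mu(\tilde p_\mu-p_\mu).
$$
By \eqref{tol}, the minimality of $k_\mu$ and the inequality $m^{-1/2}<\vep$,
$$
\|\xi_\mu'\|\le\sqrt{k_\mu/m}+\vep\le\sqrt{(k_\mu-1)/m}+2\vep
\le\frac{\|\xi_\mu\|+3\vep}{|x|_a}.
$$
Since $3\vep\sqrt d\le\eta$, we get
$\big(\sum_\mu\|\xi_\mu'\|^2\big)^{1/2}\le(\|y\|+\eta)/|x|_a$. Together with
\eqref{goal} this gives the required bound for $\|Gu-f\|$.
\medskip

{\it Step 6. The choice of $\Theta$.} Suppose first that $f=Fx$, where
$F\in\{S\}'$ and $|F|_b\le1$. Let $\Theta$ act as $F$ on each $c_j$ and as zero
on each $r_\mu$. Then $c_j'=f+F\gamma_j$, so \eqref{goal} holds. The operators
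$\Theta$ and $R$ act on complementary subspaces which are orthogonal in both
auxiliary norms. Hence $|G|_{\tilde b}\le1$ and
$|G|_{\tilde a}\le\max(|F|_a,1)$.

Now let $f$ be arbitrary. By Lemma \ref{poly}(i), for each $\mu$ there is a set
$I_\mu$ of exactly $q-m$ indices, and there are linear functionals
$\psi_{\mu j}$ on $X$, $j\in I_\mu$, with $\psi_{\mu j}(r_\mu(j\delta))=1$. Their
norms are bounded by a constant independent of $u$. Let $\Theta$ send a vector
with coordinates $(\hat c_j)$, $(\hat r_\mu)$ to the vector whose polynomial
coordinates vanish and whose $j$th $c$-coordinate is
$$
\frac q{q-m}\sum_{\mu:\ j\in I_\mu}
\psi_{\mu j}\big(\hat r_\mu(j\delta)\big)\,E_\mu f.
$$
It commutes with $\widetilde S$, because
$(S+j\delta)E_\mu f=(\mu+j\delta)E_\mu f$. For the vector $\Theta u$ we get
$c_j'=\frac q{q-m}\sum_\mu\mathbf 1_{I_\mu}(j)E_\mu f$. The mean of these vectors
is $f$. Since the vectors $E_\mu f$ are orthogonal for $|\cdot|_b$,
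$$
\frac1q\sum_j|c_j'-f|_b^2=\frac m{q-m}\,|f|_b^2,
$$
and \eqref{goal} follows from \eqref{Mq}. Finally, the definition of
$|\cdot|_{\tilde b}$ gives $|\Theta|_{\tilde b}\le C/\beta$, where $C$ does not
depend on $u$, $f$ or $\beta$. We fix $\beta\ge2C$. Then $|G|_{\tilde b}\le1$,
and (iv) is proved.
\end{proof}
\medskip

\subsection{Proof of Theorem \ref{new}.}
Let $(w_n)_{n\ge1}$ be dense in $\Sigma$. Start with $H_0=\C$, $T_0=0$, the
usual norm $\|\cdot\|$, and $|\cdot|_{a_0}=|\cdot|_{b_0}=\frac12\|\cdot\|$. For
$n\ge1$ apply Lemma \ref{step} to $(H_{n-1},T_{n-1})$ with the gauge
$\tau^{(n)}$, the point $w_n$ and $\eta=2^{-n}$. We obtain a stage
$$
H_n=H_{n-1}\oplus Y_n,\qquad T_n=(T_{n-1}\oplus B_n)+K_n,
$$
with auxiliary norms $|\cdot|_{a_n}$, $|\cdot|_{b_n}$. The inequality
$|\cdot|_{a_n}\le\|\cdot\|$, needed to continue, follows from (ii), since
$\frac14+\sum_{n\ge1}4^{-n}<1$.

Let $H=H_0\oplus Y_1\oplus Y_2\oplus\cdots$ and let $P_n$ be the projection onto
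$H_n$. Put
$$
A=0\oplus B_1\oplus B_2\oplus\cdots,\qquad K=\sum_{n\ge1}K_nP_n,\qquad T=A+K.
$$
Then $A$ is diagonal, $\sigma(A)=\Sigma$, and $K\prec\tau$ by Lemma \ref{sum}.
Also $T_nP_n=AP_n+\sum_{i\le n}K_iP_i$ tends to $T$ strongly.

Applying (iii) repeatedly, we extend any $F\in\{T_n\}'$ to a block diagonal
operator $\widehat F$ on $H$ with
\begin{equation}
\label{tail}
\|\widehat F(I-P_n)\|\le\max(|F|_{a_n},|F|_{b_n}).
\end{equation}
It commutes with $T_iP_i$ for all $i\ge n$, and hence with $T$.
\medskip

We show that $\{T\}'$ is transitive. Let $\|x\|=1$, let $f\in\bigcup_nH_n$ with
$\|f\|\le1/2$, and let $0<\vep\le1/2$. It suffices to find an element of $\{T\}'$
which sends $x$ to within $2\vep$ of $f$. Put $x_n=P_nx$ and $y_n=x_n-x_{n-1}$.
Choose $n_0$ so that $f\in H_{n_0}$ and $\rho=|x_{n_0}|_{a_{n_0}}>0$. By (ii),
$|x_n|_{a_n}\ge\rho$ for all $n\ge n_0$. The numbers
$$
\vep_n=\frac{2(\|y_n\|+2^{-n})}\rho
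$$
are square summable. Fix $k>n_0$ with $\sum_{n\ge k}\vep_n^2\le\vep^2$. In
particular, $|x_{n-1}|_{a_{n-1}}\ge\|y_n\|+2^{-n}$ for $n\ge k$.

The first half of (iv) gives $F_k\in\{T_k\}'$ such that $|F_k|_{b_k}\le1$ and
$F_kx_k=f+g_k$, where $g_k\in Y_k$ and $\|g_k\|\le\vep_k$. Put
$C=\max(|F_k|_{a_k},1)$. We claim that for each $n\ge k$ there is
$F_n\in\{T_n\}'$ with
$$
|F_n|_{a_n}\le C,\qquad|F_n|_{b_n}\le1,\qquad F_nx_n=f+g_k+\dots+g_n,
$$
where $g_i\in Y_i$ and $\|g_i\|\le\vep_i$. Suppose $F_n$ has been found. The
vectors $g_i$ are orthogonal, so $\|F_nx_n-f\|\le\vep$ and $\|F_nx_n\|\le1$. The
second half of (iv), applied to the vector $x_{n+1}$ and the target $F_nx_n$,
then gives $F_{n+1}$. Now \eqref{tail} yields
$$
\|\widehat F_nx-f\|\le\vep+C\|x-x_n\|,
$$
which is less than $2\vep$ for large $n$. Thus $\{T\}'$ is transitive.
\medskip

It remains to find $\Gamma$ and $L$. Define positive finite rank operators $Q_n$
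on $H$ by $\langle Q_nx,x\rangle=|P_nx|_{a_n}^2$. By (ii),
$0\le Q_n-Q_{n-1}\le4^{-n}I$. So the $Q_n$ increase and converge in norm to a
compact positive operator $Q$. It is injective, since $Qx=0$ implies $P_nx=0$
for all $n$. Each $T_n$ is a self-adjoint contraction for $|\cdot|_{a_n}$.
Passing to the limit, we obtain
$$
\langle QTx,y\rangle=\langle Qx,Ty\rangle,\qquad
\langle QTx,Tx\rangle\le\langle Qx,x\rangle.
$$
Put $\Gamma=Q^{1/2}$. Then the formula $L\Gamma x=\Gamma Tx$ defines a
self-adjoint contraction $L$ on $H$, and $T^*\Gamma=\Gamma L$. The hyperinvariant
subspaces of $T^*$ are the orthogonal complements of those of $T$, and
$\sigma(A^*)=\Sigma$. So $T^*=A^*+K^*$ has all the properties stated in the
theorem.
\qed
\medskip

\subsection{Proof of Theorems \ref{unit}--\ref{norm}.}
Take the operator of Theorem \ref{new} for the gauge $\tau^{(1)}$ and conjugate
it by the unitary operator given by Lemma \ref{wvn} for the gauge $\tau^{(2)}$.
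By Lemma \ref{sum}, in case (N) this proves Theorem \ref{norm}. In case (S) it
proves the ``if'' part of Theorem \ref{self} for the interval $[-1,1]$, and other
intervals are obtained by an affine change of variable. These operations
preserve the existence of $\Gamma$ and $L$. The ``only if'' part of Theorem
\ref{self} is Theorem \ref{macaev}.
\medskip

We turn to Theorem \ref{unit}. Clearly, (iii) implies (ii). To see that (ii)
implies (i), let $V=U+K$ with $\sum s_n(K)/n<\infty$. This operator is Fredholm
of index zero. If it is not invertible, its kernel is a nontrivial
hyperinvariant subspace. Otherwise
$$
V+V^{-1}=U+U^*+(K-V^{-1}KU^*)
$$
satisfies the hypotheses of Theorem \ref{macaev}. Since
$\{V\}'\subset\{V+V^{-1}\}'$, its hyperinvariant subspaces are hyperinvariant for
$V$.

Now assume (i). Write $\sigma(U)=\{\zeta e^{i\theta}:|\theta|\le\theta_0\}$, where
$\zeta\in\T$ and $0<\theta_0\le\pi$. Put
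$$
A=\tan\Big(\frac14\arg(\bar\zeta U)\Big),\qquad
\omega(t)=\frac{1+it}{1-it},
$$
with $\arg$ taking values in $(-\pi,\pi]$. Then $A$ is self-adjoint, its spectrum
is a nondegenerate interval, and $U=\zeta\omega(A)^2$. By the above, there is an
operator $T=A+K_0$ with $s_n(K_0)\le\min(1,\tau_{2n})/24$ whose commutant is
transitive and which satisfies $T\Gamma=\Gamma L$ as in Theorem \ref{new}. Put
$V=\zeta\omega(T)^2$. We have $\|(I-iT)^{-1}\|\le2$, $\|\omega(T)\|\le5$, and
$$
\Delta:=\omega(T)-\omega(A)=2i(I-iT)^{-1}K_0(I-iA)^{-1}.
$$
Since $V-U=\zeta(\omega(T)\Delta+\Delta\omega(A))$, it follows that
$$
s_{2n-1}(V-U)\le6s_n(\Delta)\le24s_n(K_0)\le\tau_{2n}.
$$
Thus $V-U\prec\tau$. The commutant of $V$ contains that of $T$, so it is
transitive.

To prove hypercyclicity we use the intertwining with a unitary operator, an idea
familiar from the ergodic approach to linear dynamics \cite{fly},
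\cite[Chapter 5]{BM}. We have $V\Gamma=\Gamma W$, where $W=\zeta\omega(L)^2$ is
unitary. The operator $V$ is not scalar and its eigenspaces are hyperinvariant,
so it has no eigenvectors. As $\Gamma$ is injective, $W$ has none either. By
Wiener's theorem on Fourier coefficients of continuous measures and the
compactness of $\Gamma$, for any vectors $g,h$,
$$
\frac1n\sum_{k=1}^n\big(\|\Gamma W^kg\|^2+\|\Gamma W^{-k}h\|^2\big)\to0.
$$
So there are $k$ for which both terms are arbitrarily small. For such $k$ the
vector $z=\Gamma g+\Gamma W^{-k}h$ is close to $\Gamma g$, while
$V^kz=\Gamma W^kg+\Gamma h$ is close to $\Gamma h$. Since $\Gamma$ has dense
range, $V$ is topologically transitive. By Birkhoff's theorem
\cite[Chapter 1]{BM} it is hypercyclic.
\qed
\medskip

\subsection{Compact perturbations and a link to invariant subspaces.}
\label{link}
If no bound on the singular values is prescribed, we get a complete description
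of the unitary operators which can be perturbed in this way.

\begin{corollary}
A unitary operator $U$ has a non-scalar compact perturbation without nontrivial
hyperinvariant subspaces if and only if its essential spectrum is a
nondegenerate arc or $\T$. In this case the perturbed operator can be chosen
hypercyclic.
\end{corollary}

\begin{proof}
Let $V$ be such a perturbation. It has no eigenvalues, and $V-\lambda$ is
Fredholm of index zero for $\lambda$ outside the essential spectrum of $U$. So
$\sigma(V)$ coincides with this essential spectrum. It is connected, since the
range of a Riesz projection is hyperinvariant. It is not a point, since
otherwise $V$ would be a scalar plus a nonzero compact operator, and such
operators have nontrivial hyperinvariant subspaces \cite{lom1}.

Conversely, move each eigenvalue of $U$ lying outside the essential spectrum to
a nearest point of the essential spectrum. This is a compact perturbation, and
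Theorem \ref{unit} applies to the resulting unitary operator.
\end{proof}

In case (S) the matrices of Lemma \ref{matr} are real, and the proof of Theorem
\ref{new} works without change over the real field. On a real Hilbert space
every compact perturbation of a self-adjoint operator has a nontrivial invariant
subspace \cite{sim}. We conclude that ``invariant'' cannot be replaced by
``hyperinvariant'' in that theorem.

Our operators do have invariant subspaces. Indeed, in the proof of Theorem
\ref{new} any spectral projection $E$ of $T_n$ extends to a bounded idempotent
$\widehat E$ commuting with $T$. We do not know whether every compact
perturbation of a unitary operator on a complex Hilbert space has a nontrivial
invariant subspace. By Theorem \ref{unit}, beyond Macaev's ideal such a subspace
cannot in general be obtained from eigenvectors, from spectral subspaces, or by
any other construction that respects the commutant.

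\end{document}
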